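\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{setup}[thm]{Setup}

\newcommand{\bG}{\mathbf G}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A global form of the Grothendieck--Serre conjecture\\ for regular rings and their henselian thickenings}
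\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(A,I)$ be a henselian pair such that $A/I$ is regular, possibly ramified and not necessarily local. Let $E$ be a principal bundle under a reductive $A$-group scheme, generically trivial modulo $I$. We prove that $E$ is induced from a Zariski locally trivial bundle on a smooth $\ZZ$-scheme, and that $E$ is trivial over every local-global $A$-algebra. We also prove a principalization theorem for arbitrary regular rings, in which derived blow-ups replace blow-ups in regular centers.
\end{abstract}

\section{The main theorem and two auxiliary theorems}

Our purpose is to establish Theorem \ref{Main} below. Regular rings are Noetherian. A ring is \emph{local-global} if every polynomial in several variables whose values generate the unit ideal takes a unit value. Examples are semilocal rings, Nagata rings $B(t)$ of arbitrary rings $B$, and the ring of all algebraic integers.

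\begin{thm}\label{Main}
Let $(A,I)$ be a henselian pair such that $R=A/I$ is regular. Let $\bG$ be a reductive $A$-group scheme, and let $E$ be a principal $\bG$-bundle over $A$ which is trivial at the generic points of $\Spec R$. Then
\begin{itemize}
\item[(a)] the pair $(\bG,E)$ is the pull-back of a pair $(\bG_M,E_M)$ over a smooth affine $\ZZ$-scheme $M$, with $\bG_M$ reductive and $E_M$ Zariski locally trivial;
\item[(b)] $E$ is trivial over every local-global $A$-algebra.
\end{itemize}
\end{thm}

\begin{rem}
The ring $A$ may be singular or non-Noetherian, and the conclusion applies also at the points outside $V(I)$. For $I=0$, twisting shows that generically isomorphic $\bG$-bundles over any regular ring become isomorphic over each local-global algebra. For $I=0$ and $A$ local this is the Grothendieck--Serre conjecture.

The conjecture was proved for rings containing a field in \cite{FP,Pa}. For rings geometrically regular over a DVR, the constant case is due to Guo--Liu \cite{GL} and Panin--Stavrova \cite{PS}, the quasi-split and totally isotropic cases to \v Cesnavi\v cius \cite{Ce} and \v Cesnavi\v cius--Fedorov \cite{CF}, and the general case to Liu \cite{Li}. Guo \cite{Gu} treats quasi-split groups over all two-dimensional regular local rings.
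\end{rem}

\begin{rem}
Local triviality modulo $I$ is not enough for Theorem \ref{Main}. By \cite{Oj} there is a ring $R$, which we may take finitely generated, carrying a Zariski locally trivial Azumaya algebra with non-zero Brauer class. Let $A$ be the henselization of a polynomial ring along $R$. The algebra lifts to $A$, and the lift is not generically trivial, because $A$ is regular. So (a) and (b) both fail.
\end{rem}

We use \cite[Thm.~1.2]{Li} in the following form, and call it \emph{Liu's theorem}: over a semilocal ring of a smooth affine $\ZZ$-scheme, a generically trivial principal bundle under a reductive group scheme is trivial.

\begin{thm}\label{uniform}
Let $M$ be a smooth quasi-projective $\ZZ$-scheme, $\bG$ a reductive $M$-group scheme and $E$ a generically trivial $\bG$-bundle. Then $E$ is trivial over an open subscheme $W\subset\Aff^r_M$, for some $r$, whose fibre over each $m\in M$ has a $k(m)$-point.
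\end{thm}

\begin{proof}
Choose sections $f_1,\dots,f_n$ of an ample line bundle on a projective closure of $M$ which cut out the boundary. The open set $\{\sum\mu_if_i\ne0\}\subset\Aff^n_M$ is affine and has a rational point in each fibre. So we may assume that $M$ is affine and connected.

\emph{Claim.} Let $\sigma$ be a rational section of $E$ over $N=\Aff^r_M$ with domain $N_\sigma$, and let $y\in N$. Then $E$ has a rational section over $N\times\Aff^1$ which is defined along $N_\sigma\times0$ and at a $k(y)$-point of $y\times\Aff^1$.

By Liu's theorem $E$ has a section $\tau$ on a neighborhood $N_f$ of $y$. Since $E$ is affine and $N$ is regular, we may assume that $N_f\cap N_\sigma=N_{fh}$. Write $\sigma=\tau g$. The scheme $Q=\{u(1-u)=hv\}\subset N_f\times\Aff^2$ is smooth over $N_f$, with sections $\iota_0=(0,0)$ and $\iota_1=(1,0)$. It is the union of
$$Q_0=Q-\{h=0,\ u=1\}\quad\text{and}\quad Q_1=Q-\{h=0,\ u=0\},$$
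and $Q_0\cap Q_1=Q_h$. Glue the trivial bundles on $Q_0$ and $Q_1$ by $g$, and apply Liu's theorem at the points $\iota_0(y),\iota_1(y)$. After shrinking $N_f$, we get an open $Q^\circ$ containing both sections and $\gamma_i\in\bG(Q^\circ\cap Q_i)$ with $\gamma_1=g\gamma_0$. Put
$$d=\epsilon+h(1-\epsilon),\qquad
\sigma_\epsilon=\tau\cdot\gamma_1\big(\epsilon/d,\ \epsilon(1-\epsilon)/d^2\big)\cdot(\iota_0^*\gamma_0)^{-1}.$$
This section is defined along $N_{fh}\times0$, where it equals $\sigma$, and along $N_f\times1$. Now use Quillen's dilation \cite{Qu}. Over an affine open $\Spec B\subset N_\sigma$ the coordinates of $\sigma_\epsilon$ are fractions $p/q$ with $p,q\in B_f[\epsilon]$, $p(0)\in B$ and $q(0)=1$. Hence $\sigma_{f^n\epsilon}$ is defined along $N_\sigma\times0$ for $n\gg0$. It is also defined at $(y,f(y)^{-n})$. This proves the Claim.

By the Claim and Noetherian induction we find $\sigma$ whose domain meets every fibre. Such a fibre can lack rational points only if $k(m)$ is finite of bounded cardinality. There are finitely many such $m$, and we apply the Claim to each point $(m,0)$ in turn.
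\end{proof}

\begin{notation}
From now on schemes may be derived, in the sense of simplicial commutative rings. Fibre products, zero loci, direct images and finite presentation are understood in the derived sense. A \emph{model} is a derived scheme of finite presentation over $\ZZ$ with an ample line bundle. On a model, a perfect complex of homological Tor-amplitude $[0,1]$ is the cone of a map of vector bundles. We say that it has \emph{length one}.
\end{notation}

\begin{defn}
Let $\cK=\cone(\varphi\colon E_1\to E_0)$ be a complex of length one and rank one on $X$, where $\varphi$ has a kernel of dimension $\le1$ at each point. The zero locus $X_1\subset\Pro(E_0)$ of $E_1\to\cO(1)$ depends only on $\cK$. We call $\pi\colon X_1\to X$ a \emph{step}. A \emph{tower} is a finite composition of steps.
\end{defn}

Locally a step is $\{au=bv\}\subset\Pro^1_X$, the derived blow-up of $(a,b)$ in the sense of \cite{KR}. In particular $\pi_*\cO=\cO$. The classical geometric fibres are points and projective lines. We call the latter \emph{lines}.

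\begin{thm}\label{descent}
Let $S$ be a smooth affine $\ZZ$-scheme with a reductive group scheme $\bG$ and a $\bG$-bundle $E$. Call a model $X\to S$ \emph{liftable} if it factors through a smooth quasi-projective $S$-scheme on which $E$ is generically trivial. If $X_1\to X$ is a step and $X_1$ is liftable, then $X$ is liftable.
\end{thm}

\begin{lem}\label{avoid}
Let $N\subset\Pro^r_S$ be locally closed and smooth over $S$, and let $X_1\to N$ be non-constant on each line. Let $\Sigma\subset N$ be closed, nowhere dense, and contain the image of no line. Then some form of positive degree vanishes on $\Sigma$, but on no line and on no component of $N$.
\end{lem}

\begin{proof}
For $e\gg0$ there are forms $\delta_1,\dots,\delta_m$ of degree $e$ which cut out $\Sigma$ and whose restrictions to each line span a space of dimension $>\dim X$. The $c\in\Aff^m_\ZZ$ for which $\sum c_i\delta_i$ vanishes on a line or at a generic point of $N$ form a constructible set with fibres of dimension $<m$ over $\ZZ$. So a primitive polynomial vanishes on this set. That polynomial takes a unit value at a point $c$ over the integers of some number field \cite{Da}. Take the norm of $\sum c_i\delta_i$.
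\end{proof}

\begin{lem}\label{sections}
Let $X\to H$ be an affine morphism of models, $\cK$ a complex of length one on $H$, and $\alpha$ a section of $\cK|_X$. There is a map $V\to\cK$ from a vector bundle, surjective on $\pi_0$, such that $\alpha$ lifts to $V|_X$.
\end{lem}

\begin{proof}
Write $\cK=\cone(K_1\to K_0)$. The obstruction to lifting $\alpha$ to $K_0$ lies in $H^1(X,K_1)$. Choose generating sections $f_1,\dots,f_m$ of an ample bundle $\cO(1)$ with all $H_{f_i}$ affine. For $n\gg0$ the subbundle inclusion $(f_i^n)\colon K_1\to K_1(n)^m$ kills the obstruction. Let $V$ be the push-out of $K_0$ along it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
Let $\xi\colon X_1\to M\subset\Pro^N_S$ show that $X_1$ is liftable. We shall deform $X$ to a smooth scheme and deform $\xi$ only along the poles of a trivialization.

\emph{An ambient step.} Use an embedding of the truncation of $X$ in a projective space, and the classifying maps of twists of $E_0,E_1$ to Grassmannians. They give an affine morphism $X\to H$ to a smooth quasi-projective $S$-scheme, open in a bundle of homomorphisms, such that $\varphi$ is the pull-back of the universal homomorphism. Thus $X_1=X\times_HH_1$, where $\pi\colon H_1\to H$ is the blow-up of an $S$-smooth center of codimension two.

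Let $L$ be a high power of an ample line bundle on $H_1$. Sections of $L\otimes\xi^*\cO(-1)$ give a map $X_1\to\Pro^r_S$, $r\ge1$, which is non-constant on lines.

\emph{Position of the poles.} By Theorem \ref{uniform} and a substitution $t\mapsto(t^d,t^{d^2},\dots)$, the bundle $E$ has a section $\sigma_0$ on a fibrewise dense open $W\subset\Aff^1_M$. The complement of $W$ is cut out by finitely many polynomials. Hence rational functions on lines whose graphs map into this complement have bounded degree.

By Lemma \ref{avoid} some form $f$ on $\Pro^r_S$ vanishes on no line. Let $m_j$ run over the monomials of degree $\deg f$. On each line the functions $m_j/f$ have bounded degree and are not all constant. So for rapidly increasing $n_j$, the function $y=\sum(m_j/f)^{n_j}$ has degree exceeding the above bound on every line. The rational section $\sigma=\sigma_0(m,y)$ on $M\times\Pro^r$ is then defined at the generic point of each line.

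Replace $M$ by $M\times\Pro^r$ in its Segre embedding and apply Lemma \ref{avoid} again. Now $\xi$ is given by a vector $s$ of sections of $L$, and there is a form $\delta$ of degree $e$ such that
\begin{itemize}
\item $\sigma$ is a section of $E$ on the dense open set $M-V(\delta)$;
\item the zero locus of $\delta(s)$ is finite over $X$.
\end{itemize}
Let $\gamma(m_1,m_2)$ be the automorphism of $E$ taking $\sigma(m_1)$ to $\sigma(m_2)$. On the square of an affine chart of $M$, generators of the augmentation ideal of $\operatorname{Aut}(E)$ pull back under $\gamma$ to fractions
\begin{equation}\label{poles}
b/(\delta(m_1)\delta(m_2))^k,\qquad b\text{ in the ideal of the diagonal.}
\end{equation}
Fix $k\ge1$ which works for a finite atlas, and put $n=2k$.

\emph{Deformation along the poles.} Let $M^*$ be the punctured cone over $M$, twisted by $L$. Let $\cM$ be the derived stack which assigns to an $H$-scheme $T$ the following data:
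\begin{itemize}
\item a section $\delta'$ of $L^e$ on $T_1=T\times_HH_1$ whose zero locus $D$ is finite over $T$;
\item sections $s'$ of $M^*$ and $c$ of $\mathbb G_m$ over the zero locus $D_n$ of $\delta'^n$;
\item a homotopy $c\,\delta(s')\simeq\delta'$ on $D_n$.
\end{itemize}
The triple $(\delta(s),s,1)$ is an $X$-point of $\cM$.

The stack $\cM$ is smooth over $H$ along $X$. Indeed, take a geometric point of $X$ with derived fibre $F$. Since $s$ is defined on all of $F$, the relative tangent complex is the fibre of the map
$$\Gamma(D_n,s^*T_{M^*})\oplus\Gamma(D_n,\cO)\oplus\Gamma(F,L^e)\longrightarrow\Gamma(D_n,L^e)$$
which sends $(\dot s,\dot c,\dot\delta)$ to $d\delta(\dot s)+\dot c\,\delta'-\dot\delta$. All four complexes are connective. The map is onto on $\pi_0$, because $H^1(F,\cO)=0$ makes $H^0(F,L^e)\to H^0(D,L^e)$ onto. So the fibre is connective, as required.

Next we lift $X\to\cM$ to a model $M'$ smooth over $\cM$. The complex $\pi_*L^e$ has length one. Lemma \ref{sections} gives a vector bundle $H'\to H$, receiving $X$, with a universal section $\delta'$. Shrink $H'$ so that $D$ is finite over it. Then $D_n$ is a Cartier divisor in the regular scheme $H'_1$, finite over $H'$. By the Auslander--Buchsbaum formula, direct images of vector bundles on $D_n$ have length one. Lemma \ref{sections} therefore gives a vector bundle $H''\to H'$, receiving $X$, with a universal section $(s',c)$ of $L^{\oplus(N+1)}\oplus\cO$ over $D_n$.

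Let $M'$ classify the factorizations of $(s',c,\delta')$ over $D_n$ through the smooth subscheme $\{(y,c,c\delta(y)):y\in M^*,\ c\in\mathbb G_m\}$. After shrinking $H''$ around $X$, this subscheme is cut out near $D_n$, locally on $H''$, by a regular sequence $f_1,\dots,f_p$. Write $\pi_*\cO_{D_n}=\cone(d\colon K_1\to K_0)$ and lift the values of the $f_i$ to $\tilde f_i\in K_0$. Then $M'$ is locally $\{(k_i)\in K_1^p:dk_i=\tilde f_i\}$. So $M'$ is a model, affine over $H''$. It receives $X$, and it is smooth over $\cM$ because the maps of Lemma \ref{sections} are onto on $\pi_0$. Shrink $M'$ so that it is smooth over $H$. It is now a classical scheme.

The section $\delta'$ is generically non-zero on $M'_1$. Indeed, away from the center of $\pi$, the stack $\cM$ has the smooth chart $\{c\delta(y)-\delta'=q\delta'^n\}$ near $\delta'=0$. There this chart is \'etale over the space of triples $(y,c,q)$, and $\delta'$ is a unit multiple of $\delta(y)$.

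\emph{Regluing the bundle.} Let $Q$ be the dilatation of $M'_1\times_SM$ along the graph of $s'$, relative to the divisor $D_n$. Shrink it to the open set where $\delta(m)$ and $\delta'$ generate the same ideal. Since $n\ge2$, this removes no point over $D$. The scheme $Q$ is smooth over $M'_1$, and its image contains $D$. By the universal property of dilatations in regularly immersed centers, which holds for derived schemes, $\xi$ lifts to $X_1\to Q$.

On $Q\times_{M'_1}Q$ we have $m_1\equiv m_2$ modulo $\delta'^n$. By \eqref{poles}, $\gamma$ extends over this scheme. It is a descent datum for $E_Q$, and it preserves $\sigma$ away from $D$. Descend, and glue the result to the trivial bundle on $M'_1-D$. We obtain a generically trivial $\bG$-bundle $E'$ on $M'_1$. The map $X_1\to Q$ identifies $E'|_{X_1}$ with $E|_{X_1}$.

The trivial bundle on $\Pro^1$ is rigid. So we can shrink $M'$ around $X$ until $E'$ is trivial on all geometric fibres of $\pi$. Then $E'=\pi^*E''$ for a $\bG$-bundle $E''$ on $M'$. To see this, embed $\bG$ locally in $\mathrm{GL}_m$. A vector bundle which is trivial on the fibres of this blow-up descends. Its reduction to $\bG$ descends because $\mathrm{GL}_m/\bG$ is affine and $\pi_*\cO=\cO$.

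For the same reason the isomorphism over $X_1$ descends to $E''|_X\cong E|_X$. Thus $X$ maps to the smooth scheme $\operatorname{Isom}(E'',E)$, on which $E$ is generically trivial.
\end{proof}

\section{Proof of Theorem \ref{Main}}

We use Theorem \ref{geom}, which is proved in Section \ref{proofgeom}. We also use Nath's theorem \cite[Thm.~1.2]{Na}: a reductive group scheme which splits over a finite \'etale cover of the base is a fibrewise dense open subscheme of a smooth projective scheme, to which left and right translations extend.

\begin{proof}[Proof of Theorem \ref{Main}]
Idempotents lift to $A$, so we may assume that $R$ is a domain. Let $\bG_0$ be the split form of $\bG_R$ over $\ZZ$. As $R$ is normal, $(\bG,E)_R$ is given by a torsor under $\mathbf H=\bG_0\rtimes(\bG_0^{\rm ad}\rtimes\Delta)$, where $\Delta$ is a finite group of pinned automorphisms.

Embed $\mathbf H$ in $\mathrm{GL}_m$. The quotient $\mathrm{GL}_m/\mathbf H$ is affine \cite[\S9]{Al}. For $l\gg0$ let $S$ be the quotient by $\mathbf H$ of the scheme of pairs of $l\times m$ and $m\times l$ matrices whose product in the reverse order is $1_m$. Then $S$ is smooth and affine over $\ZZ$. It carries a pair, again denoted $(\bG,E)$, which induces the given pair along a map $\Spec R\to S$.

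The quasi-split inner form $\bG'$ of $\bG$ over $S$ splits over a $\Delta$-cover. The group $(\bG'\times\bG')/\operatorname{Cent}(\bG')$ acts on Nath's compactification of $\bG'$, and $E$ is the twist of $\bG'$ by a torsor under this group. A power of an ample line bundle is linearizable \cite{Su}. Hence twisting gives a smooth projective $S$-scheme $\bar E$ containing $E$ as a fibrewise dense open subscheme. The bundle $E$ is generically trivial on $\bar E$.

By hypothesis $\bar E_R$ has a generic section. By Theorem \ref{geom} some tower over $R$ maps to $\bar E_R$. The tower and the map descend to an affine model $X$ with $\Spec R\to X\to S$. The top of the descended tower is liftable. By Theorem \ref{descent}, applied to each step, $X$ is liftable. So $\Spec R\to S$ factors through a smooth quasi-projective scheme $M$ on which $E$ is generically trivial. Replacing $M$ by a Jouanolou torsor, we make it affine. By Liu's theorem $E_M$ is Zariski locally trivial.

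Points of smooth quasi-affine schemes lift along henselian pairs \cite[\S2.1]{BC}. So $\Spec R\to M$ extends to $\Spec A$. The scheme of isomorphisms between the pull-back of $(\bG_M,E_M)$ and the given pair is smooth over $A$. It is affine over a separated \'etale $A$-scheme, so its quasi-compact open subschemes are quasi-affine. Hence its $R$-point lifts too. This proves (a).

Let $B$ be a local-global $A$-algebra. Take $W\subset\Aff^r_M$ as in Theorem \ref{uniform}, with complement $V(f_1,\dots,f_p)$. The polynomial $\sum y_if_i(\lambda)$ takes a non-zero value over each residue field of $B$. So it takes a unit value over $B$. This gives a $B$-point of $W$ and proves (b).
\end{proof}

\section{Principalization by towers over a regular ring}

A tower $T\to Y$ \emph{dominates} $P\to Y$ if there is a $Y$-morphism $T\to P$. The geometric result of the paper is the following.

\begin{thm}\label{geom}
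Let $R$ be a regular domain. Let $P$ be a projective derived $R$-scheme of finite presentation, for instance a smooth projective $R$-scheme. If $P$ has a generic section, then it is dominated by a tower.
\end{thm}

The tower may be singular and may have extra components, so this is not a resolution theorem. We now fix the language for the proof.

\begin{setup}
A \emph{space} is a pro-object of the category of models. Its points and structure sheaf are those of the limit locally ringed space (cf.\ \cite[Ch.~0, \S4]{FK}). Quasi-compact opens, perfect complexes, towers and morphisms to finitely presented objects all come from a finite stage. The spaces whose stalks we examine have only finitely many non-zero homotopy sheaves. We write $\cO_y$ for the stalk of $\pi_0\cO$.

A \emph{family of supports} $\Omega$ is an increasing sequence of closed subsets with quasi-compact complements. A single closed set is a constant sequence. A morphism, or a tower, is \emph{supported in $\Omega$} if it is an isomorphism, step by step, outside one member of $\Omega$.

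A tower over a quasi-compact open subset of $Y$, supported in a set closed in $Y$, \emph{extends by the identity} to $Y$. Indeed, $\cK\otimes(\det\cK)^{-1}$ is canonically trivial outside the support, so it glues with $\cO$.
\end{setup}

\begin{defn}
A morphism $Y'\to Y$ is a \emph{cover} (supported in $\Omega$) if every finitely presented quasi-projective $P\to Y$ through which it factors is dominated by a tower (supported in $\Omega$).
\end{defn}

Covers are stable under cofiltered limits and under restriction to quasi-compact opens. They are also stable under composition. Indeed, a tower over $Y'$ with a map to $P$ descends to a finitely presented $P_1$ through which $Y'$ factors, and we pull it back along a tower dominating $P_1$.

\begin{lem}\label{approx}
Let $Y$ be classical, and let $B\to Y$ be the blow-up of an ideal $J$ of finite type with zero set $Z$. Then $B$ is a cofiltered limit of finitely presented projective morphisms supported in $Z$.
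\end{lem}

\begin{proof}
At a Noetherian stage, approximate $\cO/J$ by a perfect complex supported on $Z$ \cite[Tag 08ES]{SP}. This gives a connective perfect complex $\cK\to J$ which is onto on $\pi_0$ and an isomorphism outside $Z$. Then $B$ is closed in $\Pro(\cK)$. The fibre of $\cO_{\Pro(\cK)}\to\cO_B$ is connective and supported over $Z$, and such complexes are generated by perfect ones of the same kind. So $\cO_B$ is obtained from $\cO_{\Pro(\cK)}$ by attaching cells along connective perfect complexes supported over $Z$. The finite attachments form the required system.
\end{proof}

\begin{setup}
A section $x$ of a line bundle on $Y$ is a \emph{divisor} if its derived zero locus is classical. Then $\pi_0\cO$ has no $x$-torsion and $\cO=\pi_0\cO\times_{\pi_0\cO[1/x]}\cO[1/x]$. So vector bundles and morphisms can be glued from the classical truncation and from $Y[1/x]$.

An ideal of finite type is \emph{admissible} if it contains a power of $x$. An \emph{admissible divisor} is a Cartier divisor which is trivial outside $V(x)$. A \emph{modification} is a finitely presented projective morphism supported in $V(x)$.

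We call $Y$ \emph{valuative} if all admissible ideals are invertible. Then any section over $Y[1/x]$ of a projective morphism extends to $Y$. Moreover, for $y\in V(x)$ the ideal $\fp_y=\bigcap x^n\cO_y$ is $x$-divisible, and $V_y=\cO_y/\fp_y$ is a valuation ring with fraction field $K_y=V_y[1/x]$ \cite[Ch.~0, \S8.7]{FK}.

A \emph{monomial group} is a group $\Gamma\ni x$ of admissible divisors which is closed under sums of fractional ideals. It is lattice ordered, and it is totally ordered at each point. We write it additively, put $\gamma^+=\max(\gamma,0)$, and denote a divisor and its local equation by the same letter. For $\gamma\in\Gamma$ and $y\in V(x)$ put
$$h(\gamma)(y)=\sup\{a/b:\ b>0,\ b\gamma\ge ax\text{ at }y\}.$$
This is a continuous real function on $V(x)$. For $\kappa\in\Gamma$ let $\Omega_\kappa$ be the family $V((q\kappa-x)^+)$, $q\ge1$. Its union is $\{h(\kappa)>0\}$.

If $\Xi\subset V(x)$ is defined by closed conditions on functions $h(\gamma)$, the \emph{localization} $Y_\Xi$ is the limit of the quasi-compact open neighborhoods of $\Xi$.
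\end{setup}

\section{Proof of Theorem \ref{geom}}\label{proofgeom}

There are six steps. Steps 1--3 treat projective lines over a valuative base and show how to extend towers across a divisor. Step 4 glues towers along a real interval. Step 5 compares a regular local ring with a polynomial ring over its residue field. Step 6 is a Noetherian induction.

\medskip
\emph{Step 1.} Let $s_1,\dots,s_r$ be sections of line bundles on $Y$, and let $\fa\subset\ZZ[s_1,\dots,s_r]$ be a monomial ideal. Put
$$Y_\fa=Y\times_{[\Aff^r/\mathbb G_m^r]}[\operatorname{Bl}_\fa/\mathbb G_m^r].$$
By Goward's combinatorial algorithm \cite{Go}, an ideal generated by two monomials is principalized by blowing up strata of codimension two on which both vanish. Start with a monomial $z\in\fa$ and adjoin the other generators one at a time. It follows that \emph{$Y_\fa$ is dominated by a tower supported in $V(z)$}.

Now let $Y$ have a divisor $x$ and a monomial group $\Gamma$. Consider those $Y_\fa$ for which $\fa$ contains a monomial in variables belonging to $\Gamma^+$. A $Y$-space is \emph{toric} if it is obtained from these by iterated cofiltered limits. Toric spaces are covers supported in $V(x)$.

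\begin{lem}\label{cutoff}
Let $Y'\to Y$ be toric, and let $P\to Y$ be a modification supported in $\Omega_\kappa$. If $P_{Y'}$ is dominated by a tower supported in $\Omega_\kappa$, then so is $P$.
\end{lem}

\begin{proof}
The tower descends to a tower $T'$ over some $Y_\fa$. Choose $q$ such that $T'$ and $P$ are supported in $Z=V((q\kappa-x)^+)$. Put $z=(2q\kappa-x)^+$. The open set $O$ where $z\ge x$ contains $Z$.

Let $\prod s_i^{k_i}\in\fa$, with $s_i\in\Gamma^+$ and $s_i\le nx$. Replace each of these variables by the product of two variables $s_i'=\min(s_i,nz)$ and $s_i''=s_i-s_i'$. Put $\fa'=\fa+(\prod s_i'^{\,k_i})$. The $s_i''$ are invertible on $O$, so $Y_{\fa'}$ maps to $Y_\fa$ over $O$. A tower $T$ supported in $V(z)$ dominates $Y_{\fa'}$. Pull $T'$ back to $T|_O$ and extend it by the identity. The result maps to $P$ over $O$, and outside $Z$ the morphism $P\to Y$ is an isomorphism.
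\end{proof}

Let $T_0,T_1$ be the coordinates of a split $\Pro^1$-bundle $\Pro$ over $Y$, and put $u=T_1/T_0$. Let $Y\la u\ra$ be the limit of the blow-ups of $\Pro$ in the admissible ideals generated by monomials $\gamma T_0^aT_1^b$, $\gamma\in\Gamma^+$. These ideals generate a monomial group on it. A local ring of $Y\la u\ra$ over $y\in V(x)$ is a localization of a graded ring
\begin{equation}\label{graded}
\bigoplus_{a\in\ZZ}I_au^a\subset\cO_y[1/x][u^{\pm1}],
\end{equation}
where each $I_a$ is zero or a union of a chain of modules $\gamma\cO_y$. So $Y\la u\ra$ is flat over $Y$.

The same description shows that $Y\la u\ra$ is the base change, twisted by the relevant line bundles, of the analogous space over $\ZZ[\Gamma^+]$. For derived $Y$ we take this as the definition. The positive cone of a lattice ordered abelian group is a filtered colimit of monoids $\mathbb N^r$ \cite{EHS}. Hence $Y\la u\ra$ is toric over $\Pro$.

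Call a section $F$ of a line bundle $L$ \emph{regular} if there is a directed set $\fM\subset\Gamma^+$ of divisors dividing $F$ such that
$$F\colon\cN/x\cN\to L/xL\quad\text{is injective, where }\cN=\bigcup_{m\in\fM}\cO(m).$$
This map is then injective modulo every effective admissible divisor. Regularity is preserved by flat base change.

\begin{lem}\label{regular}
For a regular section $F$ there is a toric $Y$-space $Y(F)$, on which $x$ is a divisor, whose truncation is the limit of the blow-ups in the admissible ideals generated by sections $\gamma F^a$. It is the limit of the zero loci in $Y\la u\ra$ of the sections
$$G_m=(T_1-FT_0)/(T_1,mT_0),\qquad m\in\fM.$$
\end{lem}

\begin{proof}
Let $\Pro_m$ be the $\Pro^1$-bundle with coordinates $T_1,mT_0$. It gives rise to the same space $Y\la u\ra$, and $V(G_m)$ is the fibre of $Y\la u\ra\to\Pro_m$ over the section $F/m$. So the $V(G_m)$ and their limit are toric over $Y$.

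The structure sheaf of the limit is the cone of the colimit of the maps $G_m$. We check on the rings \eqref{graded} that this colimit is injective modulo $x$. If $u$ divides some $m$, the map is multiplication by $1-(F/m)(m/u)$. It is injective, as one sees on components of highest degree. Otherwise every $m$ divides $u$, and the map is $u-F$ on the pull-back of $\cN$. It is injective on components of lowest degree, since $F$ is regular and the $I_a$ are flat.

Thus $x$ is a divisor on the limit. Its truncation is therefore the closure of the section $u=F$ over $Y[1/x]$, which is the stated limit of blow-ups.
\end{proof}

On $Y(F)$ we put $h(F)=\sup_nh((F,x^n))$, a continuous function with values in $[0,\infty]$. We write $Y(\Phi)$ for the result of adjoining a well-ordered set $\Phi$ of sections in this way.

\medskip
\emph{Step 2.} Let $S$ be valuative, with the monomial group of all admissible divisors. A \emph{curve} over $S$ is a closed subspace $C$ of a projective bundle $\Pro(E_0)$, on which $x$ is a divisor, such that each $s\in V(x)$ is of one of two kinds:
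\begin{itemize}
\item[(1)] $C\to S$ is an isomorphism near $s$;
\item[(2)] the classical base change of $C$ to $V_s$ is a projective line in $\Pro(E_0)$.
\end{itemize}
A \emph{form} of degree $e$ is a section of $\operatorname{Sym}^eE_0\otimes L$, with $L$ a line bundle on $S$. The next lemma rests on MacLane's key polynomials \cite{Mc}, in the guise of minimal pairs \cite{APZ}.

\begin{lem}\label{curve}
Suppose that $C(\Phi)$ has been constructed for a set $\Phi$ of forms of degree $\le j$. Suppose that, for $s$ of the second kind, every non-zero binary form of degree $e$ over $K_s$ with $1\le e<j$ is proportional to the image of a member of $\Phi$ of degree $e$. Then every form $F$ of degree $j$ is regular on $C(\Phi)$.
\end{lem}

\begin{proof}
Let $\fM$ consist of all $m\in\Gamma^+$ dividing $F$, and let $y\in C(\Phi)$ lie over $s\in V(x)$. Suppose $m\in\Gamma$ divides $F$ over a neighborhood of $s$. Choose a section $f$ of a line bundle with $s\in S_f$ and $S_f$ inside this neighborhood, and let $d$ be the divisor $(f,x)$. Then $(m-rd)^+\in\fM$ for $r\gg0$. Hence
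\begin{equation}\label{germ}
m^{-1}\in\cN_y .
\end{equation}
This settles points of the first kind, where $F$ either generates an admissible ideal or lies in $\fp_s$.

Let $s$ be of the second kind, $K=K_s$, and let $t$ be a coordinate on the line which is regular at $y$. We may compute in the local ring $O=\cO_y/\fp_s\cO_y\subset K(t)$. Choose a valuation $\mu$ dominating $O$ and extend it to $\bar K(t)$. A \emph{monomial} is a non-zero product of a constant and images of members of $\Phi$. It is \emph{finite} if its value is at most $\mu(x^n)$ for some $n$. The ring $O$ is a localization of the $V_s[t]$-algebra generated by the ratios $M/M_0$ of monomials with $M_0$ finite and $\mu(M)\ge\mu(M_0)$.

\emph{Claim.} For a finite set $\Psi$ of non-zero images of members of $\Phi$, there is a valuation $\nu\le\mu$ on $K[t]$ with the following properties. It equals $\mu$ on $K\cup\Psi$, and $\nu(t)\ge0$. Every $f\ne0$ has an expansion $f=\sum t^{a_k}M_k$ into terms of degree $\le\deg f$, with monomials $M_k$ and $\min\mu(M_k)=\nu(f)$.

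If $\mu(t-b)<0$ for all roots $b$ of members of $\Psi$, take the Gauss valuation. Otherwise let $\beta\ge0$ be the largest of these values. Let $\phi$ be a polynomial of least degree having a root $b$ with $\mu(t-b)\ge\beta$. We can take $\phi$ in $\Psi$ if this degree is $j$, and in $\Phi$ in any case. Let $a$ be a root of $\phi$ with $\mu(t-a)$ maximal, and put
$$\nu\Big(\sum c_i(t-a)^i\Big)=\min_i\mu\big(c_i(t-a)^i\big).$$
Factoring over $\bar K$ shows that $\nu=\mu$ on $\Psi$, on $\phi$, and on polynomials of degree $<\deg\phi$. The initial forms of the latter have degree zero in $t-a$, and that of $\phi$ has positive degree. So no cancellation occurs in the $\phi$-adic expansion of $f$. This proves the Claim.

Each element of $O$ has the form $Q/(M_0D)$, where $Q/M_0$ lies in the above $V_s[t]$-algebra and $D$ is an element of this algebra with $\mu(D)=0$. If $\Psi$ contains all the factors involved, then $\nu(D)=0$ and the element has $\nu\ge0$. In particular, for $F\ne0$ in $K[t]$,
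\begin{equation}\label{expansion}
\text{each $m\in\fM$ admits an expansion of $F$ with all }\mu(M_k)\ge\mu(m).
\end{equation}

Now let $Fq\in xmO$, with $m\in\fM$ and $q=Q/(M_0D)$. For large $\Psi$ we get $\nu(F)+\nu(Q)\ge\mu(xmM_0)$. Expand $F$, and let $M_F$ be a monomial of least value in the expansion. After homogenization, the expansion holds modulo any given power $x^n$ over a neighborhood of $s$. So \eqref{germ} applies to the divisor $(M_1,M_2,\dots,x^n)$.

If $M_F$ is not finite, or if $F=0$ in $K[t]$, this gives $\cN_y=x\cN_y$, and there is nothing to prove. Otherwise $M_F^{-1}\in\cN_y$. Every monomial in the expansion of $Q$ has value at least $\mu(xmM_0/M_F)$. Hence $q/m\in xM_F^{-1}O$, which proves regularity.
\end{proof}

Adjoin all forms, in order of increasing degree. The resulting space is valuative, by the above description of its local rings. Thus \emph{a curve is turned into a valuative space by a transfinite sequence of operations $Y\mapsto Y(F)$}.

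\medskip
\emph{Step 3.}

\begin{prop}\label{extension}
Let $z$ be a divisor on a classical space $Y$, and let $\Omega$ be a family of supports with a member containing $V(z)$. Suppose that each modification supported in $V(z)$ is dominated by a tower supported in $\Omega$. Let $P\to Y$ be finitely presented and projective, and let $W\subset Y$ be a quasi-compact open set. If $P$ is dominated over $W-V(z)$ by a tower $T$ supported in $\Omega$, then it is so dominated over $W$.
\end{prop}

\begin{proof}
Here $z$ plays the role of $x$. By Lemma \ref{approx} the limit of the admissible blow-ups of $Y$ is a cover supported in $\Omega$. Let $S$ be its restriction to $W$. It is valuative. It suffices to find a valuative space $S^+$, which is a cover of $S$ supported in $\Omega$, with $S^+[1/z]=T$. Indeed, the map $T\to P$ then extends to $S^+$.

By induction we may assume that $T$ is one step over $S[1/z]$, where $S$ is now any valuative space. Let the step be given by $\varphi\colon E_1\to E_0$. By flattening, $E_0$ and $E_1$ extend to vector bundles on $S$. After a twist, $\varphi$ extends too. Define $E_1^{(n)}$ on the truncation as $\{e\in z^{-n}E_1:\varphi(e)\in E_0\}$, and glue it with $E_1[1/z]$.

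Let $r$ be the rank of $E_1$. Since admissible ideals are invertible, elementary transformations near $s\in V(z)$ bring $\varphi$ to the form
$$\operatorname{diag}(d_1,\dots,d_{r-1})\oplus\binom ab,$$
where the $d_i$ divide a power of $z$. So $E_1^{(n)}=\bigoplus(d_i,z^n)^{-1}\oplus(a,b,z^n)^{-1}$ is a vector bundle. For $n\gg0$ the map $E_1^{(n)}\to E_0$ defines a step over $S$, supported in a fixed member of $\Omega$.

Let $C\subset\Pro(E_0)$ be the limit of these steps. If $a$ or $b$ is not in $\fp_s$, then $C=S$ near $s$. Otherwise the last summand becomes $\cO_s[1/z]$ in the colimit, so it imposes no equation modulo $z$. Thus $C$ is a curve over $S$ with $C[1/z]=T$. Step 2 gives $S^+$.
\end{proof}

\medskip
\emph{Step 4.} Let $Y$ be classical, with a divisor $x$ which is a function and with a monomial group. A \emph{problem} on $Y$ consists of
\begin{itemize}
\item an integer $l\ge0$;
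\item an element $\kappa$ of the monomial group of $Y\la u_1\ra\cdots\la u_l\ra$, formed with trivial $\Pro^1$-bundles;
\item a modification $P$ of this space supported in $\Omega_\kappa$.
\end{itemize}
The problem is \emph{solvable} if $P$ is dominated by a tower supported in $\Omega_\kappa$. We call $Y$ \emph{good} if every problem on it is solvable.

The operations $(F)$ and $\la u\ra$ commute. So by Lemma \ref{cutoff} a problem which is solvable on $Y(F)$ is solvable on $Y$. A problem which is solvable on a cofiltered limit is solvable at some stage. In particular a solution on $Y_\Xi$ spreads to a neighborhood of $\Xi$. If $\Omega_\kappa$ lies over $\Xi$, it then extends by the identity to $Y$.

\begin{lem}\label{glue}
Let $F$ be a regular function, and let $Y_J$ be the localization of $Y(F)$ at $\{h(F)\in J\}$. Let $0\le a<b<c\le\infty$, and suppose that $Y_{\{b\}}$ is good. A problem which is solvable on $Y_{[a,b]}$ and on $Y_{[b,c]}$ is solvable on $Y_{[a,c]}$.
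\end{lem}

\begin{proof}
Rename $Y_{[a,c]}\la u_1\ra\cdots\la u_l\ra$ as $Y$. Let $T_1,T_2$ be the two solutions, spread to open neighborhoods. Choose $z_0=(q\kappa-x)^+$ such that $P,T_1,T_2$ are supported in $V(z_0)$.

We use a new variable $w$ to separate the two towers. On $Y\la w\ra$ let $\omega=\min(\max(w,-2x),3x)$. Let $\hat Y$ be the localization at
$$\Xi=\{h(F)=b\}\cup\{h(F)\le b,\ h(\omega)\le-1\}\cup\{h(F)\ge b,\ h(\omega)\ge2\}.$$
Put
$$z=\min(z_0,\ \omega^+,\ (x-\omega)^+),\qquad\kappa'=\min(\kappa,\ \omega+x,\ 2x-\omega).$$
The set $V(z)$ lies in a member of $\Omega_{\kappa'}$, and on $\hat Y$ this family lies in $\{h(F)=b\}$. Since $Y_{\{b\}}$ is good, every modification of $\hat Y$ supported in $V(z)$ is dominated by a tower supported in $\Omega_{\kappa'}$, hence in $\Omega_\kappa$.

The set $V(z_0)-V(z)$ is the disjoint union of two open and closed parts, given by $\omega\le0$ and by $\omega\ge x$. We have $h(F)\le b$ on the first and $h(F)\ge b$ on the second. Take $T_1$ near the first part and $T_2$ near the second, and extend both by the identity. Their product dominates $P$ over $\hat Y-V(z)$. By Proposition \ref{extension}, a tower supported in $\Omega_\kappa$ dominates $P$ over $\hat Y$, and hence over an open neighborhood $U$ of $\Xi$.

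By quasi-compactness $U$ contains $\{|h(F)-b|\le\eta\}$ for some $\eta>0$. Choose positive integers $m,n$ with $n(b-\eta)-m\le-1$ and $n(b+\eta)-m\ge2$. The function $w=F^n/x^m$ defines a section of $Y\la w\ra\to Y$ with image in $U$. Pull the tower back along it.
\end{proof}

Compactness of $[0,\infty]$ now gives the following statement.
\begin{itemize}
\item[$(*)$] Suppose that $Y_{\{b\}}$ is good for a dense set of $b\in(0,\infty)$. Then a problem which is not solvable on $Y$ is not solvable on $Y_{\{b\}}$ for some $b\in[0,\infty]$.
\end{itemize}

\medskip
\emph{Step 5.} Let $O$ be a countable regular local ring with regular parameters $x,t_1,\dots,t_n$ and residue field $k$. Let $Y_0$ be the limit of the admissible monomial blow-ups of $\Spec O$, localized at $\{h(t_j)\ge1/4\text{ for all }j\}$.

\begin{prop}\label{good}
The space $Y_0$ is good.
\end{prop}

\begin{proof}
Define $C_0$ in the same way from $k[x,t_1,\dots,t_n]$. We run Step 2 on $C_0$, one variable after another, and copy it to $Y_0$ with a positive relative precision. This is in the spirit of the Krasner--Deligne comparison of local fields \cite{De}.

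Well-order the non-zero polynomials first by the last variable $t_i$ which they involve, and then by their degree in it. For an initial segment $\Phi\supset k[x]-0$ put $\Phi^+=\Phi\cup\{t_1,\dots,t_n\}$. Let $\cW_\Phi$ be the limit of the admissible monomial blow-ups of $\Spec\ZZ[x][T_F:F\in\Phi^+]$. A \emph{state} consists of such a $\Phi$ and the following data:
\begin{itemize}
\item a localization $C$ of $C_0(\Phi)$ on which $h(F)$ is constant for each $F\in\Phi$, mapped to $\cW_\Phi$ by $T_F\mapsto F$;
\item a classical space $Y$, localized along its divisor $x$, with a morphism to $\cW_\Phi$, written $T_F\mapsto\tilde F$, which gives its monomial group;
\item a number $\delta\in(0,1/4]$ and an isomorphism $Y/\fw_\delta\cong C/\fw_\delta$ over $\cW_\Phi$ between closed subspaces with underlying sets $V(x)$.
\end{itemize}
Here $\fw_\delta$ is the ideal generated by the effective monomial divisors $\gamma$ with $h(\gamma)\ge\delta$ on all of $C$. We shall show that $Y$ is good for every state.

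\emph{The initial state.} Admissible blow-ups of strata are cofinal among monomial blow-ups, and they commute with base change to $O$ and to $k[x,t]$. So $Y_0$ and $C_0$ are localizations of base changes of one space over $\ZZ[x,t]$. The ideal $\fw_{1/4}$ contains $x$ and all $t_j$. Hence $Y_0/\fw_{1/4}=C_0/\fw_{1/4}$. Lift a polynomial $x^e(c+\dots)\in k[x]$ to $x^e\tilde c$, where $\tilde c\in O$ lifts $c\ne0$. This makes $Y_0$ a state.

\emph{Adjoining a polynomial.} Let $F$ be the next polynomial, with last variable $t_i$, and let $0<\epsilon<\delta$. Put $\fw'=\fw_{\delta-\epsilon}$. We construct a regular function $\tilde F$ on $Y$ and an isomorphism
\begin{equation}\label{compare}
Y(\tilde F)/\fw'\cong C(F)/\fw'\quad\text{over }\cW_{\Phi\cup\{F\}}.
\end{equation}
If $F=t_i$ or $C$ is empty, there is nothing to do.

Let $S$ be the limit of all admissible blow-ups of $\Spec k[x,t_1,\dots,t_{i-1}]$. Then $C$ is a localization of $\Pro^1_S(\Phi\cup\{t_i\})\la t_{i+1}\ra\cdots\la t_n\ra$, away from infinity. By Lemma \ref{curve}, $F$ is regular on $C$, with a set $\fM$ whose members have constant $h$. Put $s=\sup h(\fM)$. We first find $\tilde F$ such that
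\begin{equation}\label{lift}
m\mid\tilde F\quad\text{and}\quad\tilde F/m\equiv F/m\pmod{\fw'}\qquad\text{for all }m\in\fM.
\end{equation}

If $s=\infty$, take $\tilde F=0$. Let $s<\infty$. There is an identity $cF=\sum M_k$, where $c\in k[x,t_1,\dots,t_{i-1}]$, $h(c)<\infty$, and the $M_k$ are products of members of $\Phi^+$, such that an effective monomial divisor $m_0$ with $h(m_0)\ge s-\epsilon$ divides every $M_k/c$. For $s\le\epsilon$ take the ordinary expansion and $m_0=0$. For $s>\epsilon$ apply \eqref{expansion} at one point of $C$ and clear denominators. The terms which vanish over $K_s$ have $h=\infty$.

The function $\tilde c$ defines an admissible divisor on $Y$. Put $\tilde F=\sum\tilde M_k/\tilde c$. The sections $M_k/(cm_0)$ come from $\cW_\Phi$, so $\tilde F/m_0\equiv F/m_0$ modulo $\fw_\delta$. For $m\in\fM$ the divisor $d=(m-m_0)^+$ divides $F/m_0$ and has $h(d)\le\epsilon$. Hence $\fw_\delta\subset d\,\fw'$, and \eqref{lift} follows.

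Next we check that $\tilde F$ is regular. At a point $y$, let $q\in\cN_y$ and $\tilde Fq\in\rho\cO_y$ with $\rho\in\Gamma^+$. We claim that $q\in\rho\cN_y$. If $\fw'_y\subset\rho\cO_y$, this follows from \eqref{lift} and the regularity of $F$. Otherwise $\rho\in\fw'_y$. The same comparison modulo $\fw'$ gives $q\in\gamma\cN_y$ for a generator $\gamma\le\rho$ of $\fw'_y$. Replace $(q,\rho)$ by $(q/\gamma,\rho-\gamma)$. This lowers $h(\rho)$ by at least $\delta-\epsilon$, so the process ends.

Finally, \eqref{lift} says that the equations $G_m$ of Lemma \ref{regular} for $F$ and $\tilde F$ agree modulo $\fw'$. This gives \eqref{compare}. Consequently each localization $Y_{\{b\}}$ of $Y(\tilde F)$ is a state with precision $\delta-\epsilon$. The limit of a chain of states obtained in this way is a state, provided that the precisions are bounded away from zero.

\emph{The final states.} The \emph{level} of a state is the largest $i$ with $\Phi\supset k[x,t_1,\dots,t_i]-0$. At level $n$ the space $C$ is valuative, and its admissible divisors are monomial at each point. Let $f\in\cO_{Y,y}$. If $f\notin\fw_\delta$, then modulo $\fw_\delta$ it is a unit times a monomial $\rho\notin\fw_\delta$. Since $\fw_\delta\subset\rho\,\mathfrak m_y$, the element $f$ is itself a unit times $\rho$. If $f\in\fw_\delta$, divide it by a generator of $\fw_\delta$ and repeat. So $f$ is a unit times a monomial, or lies in $\bigcap x^r\cO_y$. Thus $Y$ is valuative.

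A valuative space $Y$ is good, by induction on $l$. For $l=0$ every modification has a section. For $l>0$ we have $Y\la u_1\ra=\Pro^1_Y(\{T_0,T_1\})$. Step 2 turns this into a valuative space by operations $(F)$ and limits, and solvability descends along these.

\emph{Descending induction on the level.} Suppose that all states of level $i$ are good, and take a state of level $i-1$. Let $\Lambda\subset\mathbb R$ be the $\mathbb Q$-span of the finite values of $h$ on $k[x,t_1,\dots,t_{i-1}]$. It is countable. Call the state \emph{rigid} if some $F_0\in\Phi$ has finite $h(F_0)\notin\Lambda$.

Suppose that a rigid state carries a problem which is not solvable. The function $h$ defines a real valuation on a residue field $K$ of $k[x,t_1,\dots,t_{i-1}]$. It has only one extension to $K(F_0)$ with the given value at $F_0$, and so only finitely many such extensions to $K(t_i)$. Therefore, for each further polynomial $F$ with last variable $t_i$, the function $h(F)$ takes finitely many values. Almost all $Y_{\{b\}}$ are empty, and $(*)$ applies.

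Choose losses $\epsilon_F$ with sum $<\delta/2$ for these countably many polynomials. By $(*)$ and transfinite induction we reach a state of level $i$ on which the problem is still not solvable. This is a contradiction. So rigid states are good.

For an arbitrary state of level $i-1$, the states $Y_{\{b\}}$ with finite $b\notin\Lambda$ are rigid or of level $i$, hence good. So $(*)$ applies at every stage, and the same transfinite argument shows that the state is good.
\end{proof}

\medskip
\emph{Step 6.}

\begin{proof}[End of the proof of Theorem \ref{geom}]
Any countable subring of $R$ lies in a countable subring over which $R$ is faithfully flat. To get one, adjoin solutions of the linear systems which are solvable in $R$ and generators of the modules of linear relations, and iterate. Such a subring is regular. So we may assume that $R$ is countable.

Let $U\subset X=\Spec R$ be a maximal open set over which $P$ is dominated by a tower. It is not empty. Suppose that $y$ is a generic point of $X-U$. Let $X^*$ be the limit of the open sets containing $U\cup\{y\}$. Choose $x_1,\dots,x_d\in R$ which are regular parameters at $y$. Let $Y\to X^*$ be the limit of the blow-ups in the $\mathfrak m_y$-primary ideals which are monomial in the $x_i$.

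The morphism $Y\to X^*$ is a cover. Indeed, by Lemma \ref{approx} it is enough to dominate a morphism $P'\to X^*$ supported at $y$ through which one of these blow-ups factors. The tower of Step 1 for the functions $x_i$ maps to $P'$ near $y$, and elsewhere $P'\to X^*$ is an isomorphism.

Let $e$ be the divisor of $\mathfrak m_y$ on $Y$, let $x_i'$ be the divisor $(x_i,e^3)$, and put $z_i=(2e-x_i')^+$. The sets $V(z_i)$ cover the fibre over $y$, because at each of its points some $x_i$ generates $\mathfrak m_y$.

Fix $i$ and take $x=x_i$. The space $Y_0$ of Step 5 for $\cO_{X,y}$ is the localization of $Y$ at $\{h(e)\ge1/4\}$. On $V(z_i)$ we have $h(e)\ge1/2$. So $V(z_i)$ lies in a member of $\Omega_{3e-x}$, and the members of this family are closed in $Y$. By Proposition \ref{good} and extension by the identity, every modification of $Y$ supported in $V(z_i)$ is dominated by a tower.

Now $P$ is dominated over $U=Y-\bigcup V(z_i)$. Apply Proposition \ref{extension}, with no condition on supports, to $z_1,\dots,z_d$ in turn. It shows that $P$ is dominated over $Y$. Hence it is dominated over $X^*$, and so over an open set containing $U\cup\{y\}$. This contradicts the choice of $U$. Thus $U=X$.
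\end{proof}

\end{document}
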